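\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bk}{\mathbf k}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[A characterization of Littlewood--Paley sets]{A characterization of Littlewood--Paley sets\\ and their endpoint estimates}
\author{Claude}
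\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 42B25, 42A45. Secondary: 43A46, 11B30}
\keywords{Littlewood--Paley sets, Marcinkiewicz multipliers, $\Lambda(q)$ sets, additive cubes, endpoint estimates}

\begin{abstract}
We prove that a closed null subset of the real line which has the Littlewood--Paley property for one exponent $p\neq2$ has it for all $1<p<\infty$. This happens exactly when the set does not separate the vertices of additive cubes of arbitrarily large dimension. Every Littlewood--Paley set therefore has a finite additive order $d$, a quantity which extends the order of lacunarity. For sets of additive order $d$ we show that the square function and the Marcinkiewicz and H\"ormander--Mihlin multipliers satisfy a weak type estimate on the Orlicz space $L\exp\big(C(\log L)^{1-1/d}(\log\log L)^{1/d}\big)$, and that this is optimal for every $d$ up to the value of $C$. In particular, some Littlewood--Paley sets admit no $L\log^rL$ endpoint estimate. The main tool is an inverse theorem: a set of integers whose $\Lambda(q)$ constant is large, and nearly maximal among all scales, has a popular difference.
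\end{abstract}

\maketitle

\section{Introduction}

This paper determines the partitions of the real line into intervals for which the Littlewood--Paley theorem holds. Let $\Xi\subset\R$ be a nonempty closed set of measure zero and let $\Omega_\Xi$ be the family of components of $\R\setminus\Xi$. The associated square function is
\[
\LP_\Xi f:=\Big(\sum_{\omega\in\Omega_\Xi}|\mathrm P_\omega f|^2\Big)^{1/2},\qquad \mathrm P_\omega f:=(\ind_\omega\widehat f\,)^\vee .
\]
For $1<p<\infty$ one says that $\Xi$ has the property $\LP(p)$ if $\|\LP_\Xi f\|_p\simeq\|f\|_p$, and that $\Xi$ is a \emph{Littlewood--Paley set} if this is so for all such $p$. By a theorem of Sj\"ogren and Sj\"olin \cite{SS}, $\LP(p)$ is equivalent to the validity on $L^p(\R)$ of the Marcinkiewicz multiplier theorem, with $\Omega_\Xi$ in place of the dyadic intervals.

The model examples are the closures of the lacunary sets of order $\tau$,
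\[
\mathrm{lac}_\tau:=\{\pm2^{n_1}\pm\dots\pm2^{n_\tau}:\ n_1>\dots>n_\tau\},
\]
whose sharp endpoint theory is due to Tao and Wright \cite{TW} for $\tau=1$, and to Bakas, Ciccone, Parissis and Vitturi \cite{BCPV} in general. The model counterexample is the triadic Cantor set, and the obstruction there is additive. A \emph{cube of dimension $d$} is a family of $2^d$ points
\begin{equation}\label{eq:cube}
z_S=z+\sum_{j\in S}x_j,\qquad S\subset\{1,\dots,d\}.
\end{equation}
We say that $\Xi$ \emph{splits} the cube if these points lie in $2^d$ different intervals of $\Omega_\Xi$. Our principal result is that there is no other obstruction.

\begin{theorem}\label{thm:char}
For a nonempty closed null set $\Xi\subset\R$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\Xi$ has the property $\LP(p)$ for some $p\in(1,\infty)$, $p\neq2$.
\item[(ii)] $\Xi$ has the property $\LP(p)$ for every $p\in(1,\infty)$.
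\item[(iii)] The cubes which are split by $\Xi$ have bounded dimension.
\item[(iv)] $\Xi$ has finite additive order, in the sense of Definition~\ref{def:order} below.
\end{enumerate}
\end{theorem}

Whether (i) implies (ii) was an open problem; see the final remark of \cite{Leb}. The answer contrasts with Bourgain's theorem \cite{Bou} that the $\Lambda(q)$ property does depend on $q>2$. Theorem~\ref{thm:char} will be obtained from the quantitative Theorem~\ref{thm:main}.

\subsection{Sets of finite additive order}
To measure the size of a Littlewood--Paley set we use cubes whose generators have very different lengths and whose vertices almost belong to $\Xi$.

\begin{definition}\label{def:order}
Let $0<\eps<1$. The cube \eqref{eq:cube} is an \emph{$\eps$-cube of $\Xi$} if
\[
x_1>0,\qquad x_j\le\eps x_{j+1}\quad(1\le j<d),\qquad \dist(z_S,\Xi)\le\eps x_1\quad\text{for all }S.
\]
The set $\Xi$ has \emph{additive order at most $d$} if, for some $\eps$, it has no $\eps$-cube of dimension $d+1$.
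\end{definition}

These notions are invariant under translations and dilations. The closure of $\mathrm{lac}_\tau$ has additive order $\tau$. Indeed, it contains $\{0,2^{n_1}\}+\dots+\{0,2^{n_\tau}\}$, while the upper bound follows by induction, because two of its points at distance $x$ are within $O(x)$ of $\mathrm{lac}_{\tau-1}$, where $\mathrm{lac}_0=\{0\}$.

\subsection{Multipliers and endpoint estimates}
Write $\mathrm T_mf:=(m\widehat f\,)^\vee$. We call $m$ a normalized \emph{Marcinkiewicz multiplier} for $\Xi$ if $\sup_\omega|m|+\mathrm{Var}_\omega\, m\le1$ for all $\omega\in\Omega_\Xi$. We call it a normalized \emph{H\"ormander--Mihlin multiplier} for $\Xi$ if it is $C^1$ off $\Xi$ and
\[
|m(\xi)|\le1,\qquad |m'(\xi)|\le\dist(\xi,\Xi)^{-1},\qquad \xi\notin\Xi .
\]
The role played by the logarithm in the lacunary theory is taken over by
\[
\Psi_d(t):=\exp\Big(\big(\log(16+t)\big)^{1-1/d}\big(\log\log(16+t)\big)^{1/d}\Big).
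\]

\begin{theorem}\label{thm:main}
Let $d\ge1$ and let $\Xi$ be a nonempty closed null set with no $\eps$-cube of dimension $d+1$. Let $\mathrm T$ be either $\LP_\Xi$, or $\mathrm T_m$ with $m$ a normalized Marcinkiewicz or H\"ormander--Mihlin multiplier for $\Xi$. Then, with constants depending only on $d$ and $\eps$,
\begin{gather}
\|\mathrm T\|_{L^p\to L^p}\le\exp\big(Cq^{d-1}\log q\big),\qquad 1<p<\infty,\quad q=\max(p,p'),\label{eq:Lp}\\
\big|\{x\in\R:\,|\mathrm Tf(x)|>\alpha\}\big|\lesssim\int_\R\frac{|f|}{\alpha}\,\Psi_d\Big(\frac{|f|}{\alpha}\Big)^{C},\qquad\alpha>0.\label{eq:end}
\end{gather}
Both estimates are optimal up to the value of $C$: for every $d$ there is a set $\Xi\subset\Z$ of additive order $d$ such that both fail for $\LP_\Xi$ when $C$ is a sufficiently small positive number.
\end{theorem}

Together, Theorems~\ref{thm:char} and~\ref{thm:main} give an endpoint estimate for every set which has $\LP(p)$ for some $p\ne2$. Particular sets may do much better; for $\mathrm{lac}_\tau$ the right space for the square function is $L\log^{\tau/2}L$, by \cite{BCPV}. The example for $d=2$ shows that in general no power of the logarithm suffices.

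\subsection{A Zygmund--Bonami inequality for sets of finite additive order}
For $B\subset\Z$ and $q\geq2$ let $\Lambda_q(B)$ be the best constant in
\[
\Big\|\sum_{\xi\in B}c_\xi e^{2\pi i\xi y}\Big\|_{L^q(\T)}\le\Lambda_q(B)\Big(\sum_{\xi\in B}|c_\xi|^2\Big)^{1/2},
\]
and put $Z_q(\Xi):=\sup_{n\in\Z}\Lambda_q(\lfloor2^n\Xi\rfloor)$, where $\lfloor E\rfloor:=\{\lfloor\xi\rfloor:\xi\in E\}$. This is the multiscale Zygmund constant introduced in \cite{BCDFPV}. The core of the paper is the following counterpart of the inequalities of Zygmund and Bonami \cite{Bon} for lacunary sets.

\begin{theorem}\label{thm:zyg}
If $d\ge1$ and $\Xi$ has no $\eps$-cube of dimension $d+1$, then
\[
Z_q(\Xi)\le\exp\big(C_{d,\eps}\,q^{d-1}\log q\big),\qquad q\ge2 .
\]
\end{theorem}

It is essential that the hypothesis concerns all scales. A set of $N$ integers in $[0,O(N^2)]$ may have all its differences distinct, and yet its $\Lambda_q$ constant is at least $cN^{1/2-2/q}$. Our proof works at a scale where the $\Lambda_q$ constant is nearly maximal. Comparison with coarser scales shows that most solutions of
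\begin{equation}\label{eq:eqn}
\xi_1+\dots+\xi_{q/2}=\xi_{q/2+1}+\dots+\xi_q
\end{equation}
have a neighbouring solution which shares a fixed proportion of their entries. An interpolation inequality on $\T^2$ turns this into a single difference $x$ for which $B\cap(B-x)$ still has a large $\Lambda_q$ constant. Iteration then produces a cube.

Theorems~\ref{thm:char} and~\ref{thm:zyg} have the following consequences.

\begin{corollary}\label{cor}
Suppose that $\Xi$ has the property $\LP(p)$ for some $p\ne2$.
\begin{enumerate}
\item[(a)] For all $1<r<\infty$ and $w\in A_r$ we have $\|\LP_\Xi f\|_{L^r(w)}\simeq\|f\|_{L^r(w)}$.
\item[(b)] There are $d$ and $C$ such that, for every bounded interval $I$ and every $H\ge1$, the set $\Xi\cap I$ is covered by at most $\Psi_d(H)^C$ intervals of length $|I|/H$. In particular $\Xi$ has Assouad dimension zero.
\end{enumerate}
\end{corollary}

\subsection{Background and history}
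The bound $\|\LP_\Xi f\|_p\lesssim\|f\|_p$ holds for every $\Xi$ when $p\ge2$, by Rubio de Francia's theorem \cite{RdF}, so the issue is the range $p<2$. Sj\"ogren and Sj\"olin \cite{SS} showed that lacunary sets of finite order are Littlewood--Paley sets and that symmetric Cantor sets are not. The obstruction caused by cubes appears in \cite{SS}, \cite{HK1} and \cite{Leb}. Thus the implication (i)$\Rightarrow$(iii) of Theorem~\ref{thm:char} is essentially known, and the new part is the converse. Lebedev \cite{Leb} also proved the covering bound $O(H^{2/p'})$ for $\LP(p)$ sets with $p<2$, and left its sharpness open. Corollary~\ref{cor}(b) replaces it by a subpolynomial bound, whose form is optimal by Lemma~\ref{lem:ex}.

Littlewood--Paley sets which are not of finite lacunary order were found by Hare and Klemes; see \cite{HK2}. Their conjecture on permutations of lacunary intervals was recently proved by Kr\'ol \cite{Kr}. He showed that $Z_q(\Xi)\lesssim\sqrt q$ if the number of complementary intervals with length in $[h,2h)$ is bounded uniformly in $h$. Such sets have finite additive order; see Remark~\ref{rem:HK}. Bakas, Ciccone, Di Plinio, Fraccaroli, Parissis and Vitturi \cite{BCDFPV} proved that endpoint and sparse bounds for a general $\Xi$ are governed by its multiscale Zygmund constants. In particular, $\Xi$ is a Littlewood--Paley set if and only if $Z_q(\Xi)<\infty$ for all $q$. That analytic reduction is our starting point, and Theorem~\ref{thm:zyg} decides when its hypothesis holds.

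Two ideas in our proof have precedents in additive combinatorics. Finding two solutions of \eqref{eq:eqn} in a small box of indices resembles Garaev's treatment of convex sequences \cite{Gar}. Building a cube by repeatedly passing to $B\cap(B-x)$ is the scheme of Szemer\'edi's cube lemma \cite{Sz}.

\subsection{Structure}
Section~\ref{sec:prelim} introduces weighted sets and their trees of clusters. In Section~\ref{sec:count} we group the solutions of \eqref{eq:eqn} into few classes of neighbours. Section~\ref{sec:zyg} contains the inverse theorem, Proposition~\ref{prop:inverse}, and the proof of Theorem~\ref{thm:zyg}. Section~\ref{sec:CZ} passes from $Z_q(\Xi)$ to multipliers by a Calder\'on--Zygmund decomposition. Theorems~\ref{thm:main} and~\ref{thm:char} and Corollary~\ref{cor} are proved in Section~\ref{sec:proofs}.

\section{Preliminaries and notation}\label{sec:prelim}

We write $e(t):=e^{2\pi it}$ and $\langle|f|\rangle_{p,J}:=|J|^{-1/p}\|f\|_{L^p(J)}$. A set is $r$-separated if its distinct points are at distance at least $r$. In Sections~\ref{sec:prelim}--\ref{sec:zyg} the set $\Xi$ has no $\eps$-cube of dimension $d+1$, and $q$ is a positive multiple of $8$. Constants there may depend on $d$ and $\eps$, but on nothing else. We fix the integers
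\[
R:=\lceil1/\eps\rceil\ge2,\qquad A:=2R^{d+1},\qquad r_n:=R2^n\quad(n\ge0).
\]

\subsection{Weighted sets}
A \emph{weighted set} is a finite set $X\subset\Z\times2^{\Z}$. A point $a\in X$ has a position $\xi(a)$ and a weight $w(a)$. Distances and diameters always refer to positions. Put
\[
\|X\|:=\Big(\sum_{a\in X}w(a)^2\Big)^{1/2},\qquad F_X(y):=\sum_{a\in X}w(a)e(\xi(a)y).
\]
For finite $B\subset\Z$ let $\kappa(B)$ be the least nonnegative constant such that
\[
\|F_X\|_{L^q(\T)}\le\kappa(B)\|X\|\qquad\text{for all weighted sets }X\subset B\times2^\Z .
\]
A sum of distinct powers of $2$ is at most twice its largest term. Also, as $q$ is even, $\Lambda_q(B)$ may be tested on nonnegative coefficients with finite binary expansions. These two facts give
\begin{equation}\label{eq:kappa}
\Lambda_q(B)\le\kappa(B)\le2\Lambda_q(B).
\end{equation}
The quantity $\kappa$ is invariant under injective affine maps of $\Z$, and the triangle inequality gives
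\begin{equation}\label{eq:union}
\kappa(B_1\cup\dots\cup B_k)\le\sqrt k\,\max_i\kappa(B_i).
\end{equation}

A tuple $\ba=(a_1,\dots,a_q)\in X^q$ has \emph{weight vector} $(w(a_l))_l$. We set
\[
w(\ba):=\prod_{l}w(a_l),\qquad \sigma(\ba):=\sum_{l\le q/2}\xi(a_l)-\sum_{l>q/2}\xi(a_l),\qquad |\ba-\ba'|:=\max_l|\xi(a_l)-\xi(a_l')|.
\]
The total weight of a family $\mathcal P$ of tuples is $W(\mathcal P):=\sum_{\ba\in\mathcal P}w(\ba)$. The tuples with $\sigma(\ba)=0$ are called \emph{solutions}. They form a set $\mathcal S$ with $W(\mathcal S)=\|F_X\|_q^q$.

The points of $X$ of a given weight are ordered by position. A \emph{run} is a set of consecutive points in this order. For $k\in\Z$ we denote by $a^{[k]}$ the point which comes $k$ places after $a$, when it exists.

\subsection{Some tools for handling clusters}
Fix a nonempty finite set $\Xi_0\subset\Xi$. Call $B$ \emph{admissible} if it is a nonempty $R$-separated subset of $\lfloor2^\nu\Xi_0\rfloor$ for some $\nu\in\Z$, and let
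\[
K:=\sup\{\kappa(B):\ B\text{ admissible}\}.
\]
Then $1\le K\le2(\#\Xi_0)^{1/2}$. Our task is to bound $K$ independently of $\Xi_0$.

Let $B$ be admissible. Its \emph{clusters of level $n\geq0$} are the sets obtained by cutting $B$ at all gaps of length at least $r_n$. The clusters of level $0$ are single points. We stop at a top level $n_*\geq1$ at which $B$ is a single cluster. A cluster $\Gamma$ of level $n<n_*$ lies in a unique cluster $\widehat\Gamma$ of level $n+1$, its parent. For a cluster $\Gamma$ of level $n$ put $\beta(\Gamma):=\lfloor2^{-n}\min\Gamma\rfloor$.

\begin{lemma}\label{lem:cluster}
A cluster of level $n$ has diameter at most $Ar_n$ and at most $2A+1$ children. On the clusters of a given level the map $\beta$ is injective, and its image is admissible.
\end{lemma}

\begin{proof}
Let $B\subset\lfloor2^\nu\Xi_0\rfloor$. Every point in the convex hull of a cluster of level $n$ is within $r_n/2+1\le r_n$ of $2^\nu\Xi$. If the diameter exceeded $Ar_n$, the hull would contain a cube with generators $R^jr_n$, $1\le j\le d+1$. This would be an $\eps$-cube of $2^\nu\Xi$, which is impossible. Distinct clusters of level $n$ are at distance at least $r_n$. This bounds the number of children and shows that the values of $\beta$ are $R$-separated. These values belong to $\lfloor2^{\nu-n}\Xi_0\rfloor$.
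\end{proof}

It follows that the number
\begin{equation}\label{eq:K1}
K_1:=\max_{0\le n<n_*}\kappa\big(\{\beta(\Gamma):\ \Gamma\text{ has level }n,\ \diam\widehat\Gamma\ge r_n/(2q)\}\big)
\end{equation}
is at most $K$.

Now let $X\subset B\times2^\Z$ be a weighted set. A \emph{node} of level $n$ is a nonempty set $v=X\cap(\Gamma\times\{w\})$, where $\Gamma=\Gamma(v)$ is a cluster of level $n$ and $w=w(v)\in2^\Z$. Nodes of different levels are regarded as different, even if they coincide as sets. Each node is a run. The nodes form a forest, with one tree for each weight, and $\widehat v$ denotes the parent of $v$. For a family $\mathcal U$ of nodes we write $\|\mathcal U\|^2:=\sum_{v\in\mathcal U}w(v)^2$.

Let $Y\subset X$. A node is a \emph{fork of $Y$} if at least two of its children meet $Y$. For each weight there are at most as many forks of $Y$ as points of $Y$. A node $v$ of level $n<n_*$ is \emph{$Y$-active} if
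\[
\diam(\widehat v\cap Y)\ge r_n/(2q).
\]
These nodes form a family $\mathcal A(Y)\subset\mathcal A(X)$. The nodes of $\mathcal A(X)$ are simply called \emph{active}.

\begin{lemma}\label{lem:active}
We have $\|\mathcal A(Y)\|^2\le C\log q\,\|Y\|^2$.
\end{lemma}

\begin{proof}
If $v\in\mathcal A(Y)$ has level $n$, the lowest node $u$ containing $\widehat v\cap Y$ is a fork of $Y$. Its level $k$ satisfies $k\le n+1$ and $Ar_k\ge r_n/(2q)$. Given $u$, this leaves $O(\log q)$ choices for $\widehat v$, and $\widehat v$ has at most $2A+1$ children.
\end{proof}

A \emph{box} of level $n$ is a product $Q=v_1\times\dots\times v_q$ of nodes of level $n$, its \emph{sides}. Boxes also form a forest, with one tree for each weight vector. We put $w(Q):=\prod_lw(v_l)$, and $W(\mathcal Q):=\sum_{Q\in\mathcal Q}w(Q)$ for a family of boxes. A box of level $n$ is \emph{resonant} if it contains a tuple with $|\sigma(\ba)|\le Ar_n$.

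\section{Grouping the solutions of the additive equation}\label{sec:count}

In this section $B$ is admissible and $X\subset B\times2^\Z$ is a weighted set. We prove the following.

\begin{proposition}\label{prop:classes}
For every integer $L\ge1$ the set $\mathcal S$ can be partitioned into classes with these properties.
\begin{enumerate}
\item[(a)] If $\ba,\ba'$ are in the same class then $a'_l=a_l^{[k_l]}$ for all $l$, where
\begin{equation}\label{eq:pattern}
\max_l|k_l|<L,\qquad\prod_l(1+|k_l|)\le L^3,\qquad\#\{l:\,k_l\ne0\}\le\tfrac78q .
\end{equation}
\item[(b)] A set containing one solution from each class has total weight at most
\[
C^q\big(L^{1/6}+L^{-1/6}K^q\big)\|X\|^q .
\]
\end{enumerate}
\end{proposition}

\subsection{Two counting lemmas}
The definition of $K$ controls the resonant boxes of a single level. We can sum over levels as soon as two of the sides are confined to small families.

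\begin{lemma}\label{lem:basic}
Let $\mathcal Q$ be a family of resonant boxes and let $i\ne j$. Suppose that the $i$-th and $j$-th sides of all these boxes belong to $\mathcal U_i$ and $\mathcal U_j$ respectively. Suppose also that, for each $l\ne i,j$ and each $n$, the $l$-th sides of the boxes of level $n$ form a family of norm at most $N_l$. Then
\[
W(\mathcal Q)\le CqK^q\,\|\mathcal U_i\|\,\|\mathcal U_j\|\prod_{l\ne i,j}N_l .
\]
If $\mathcal U_i$ and $\mathcal U_j$ consist of active nodes, $K^q$ may be replaced by $K_1^2K^{q-2}$.
\end{lemma}

\begin{proof}
Fix $n$ and let $\mathcal V_{l,n}$ be the family of $l$-th sides of the boxes of level $n$ in $\mathcal Q$. The map $v\mapsto(\beta(\Gamma(v)),w(v))$ identifies $\mathcal V_{l,n}$ with a weighted set $X_l$ of the same norm. By Lemma~\ref{lem:cluster} we have $\|F_{X_l}\|_q\le K\|\mathcal V_{l,n}\|$, and for active nodes $K$ can be replaced by $K_1$.

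For $a\in v$ we have $|2^{-n}\xi(a)-\beta(\Gamma(v))|\le AR+1$. Hence a resonant box corresponds to a tuple in $X_1\times\dots\times X_q$ on which $\sigma$ takes one of $O(q)$ integer values $t$. For each $t$ these tuples have total weight
\[
\int_\T e(-ty)\prod_{l\le q/2}F_{X_l}(y)\prod_{l>q/2}\overline{F_{X_l}(y)}\,dy\le\prod_l\|F_{X_l}\|_q .
\]
Sum over $t$ and $n$, using $\sum_n\|\mathcal V_{i,n}\|\|\mathcal V_{j,n}\|\le\|\mathcal U_i\|\|\mathcal U_j\|$.
\end{proof}

Two such sides are available because two solutions cannot differ in just one entry.

\begin{lemma}\label{lem:sep}
Let $Y_1,\dots,Y_q\subset X$ and $\mathcal P\subset Y_1\times\dots\times Y_q$. Suppose that $|\sigma(\ba)|\le\frac14|\ba-\ba'|$ whenever $\ba,\ba'\in\mathcal P$ are distinct and have the same weight vector. Then
\[
W(\mathcal P)\le\big(2^q+Cq^4K_1^2K^{q-2}\big)\prod_l\|Y_l\| .
\]
\end{lemma}

\begin{proof}
The distinct weights occurring in $Y_l$ add up to at most $2\|Y_l\|$. So the tuples which share their weight vector with no other tuple of $\mathcal P$ contribute at most $2^q\prod_l\|Y_l\|$.

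For any other $\ba\in\mathcal P$ let $Q(\ba)$ be the highest box which contains $\ba$ and no other element of $\mathcal P$, and let $n$ be its level. The parent of $Q(\ba)$ contains another tuple $\ba'\in\mathcal P$, and $\rho:=|\ba-\ba'|$ satisfies $r_n\le\rho\le2Ar_n$. Since $|\sigma(\ba)|\le\rho/4$, the box $Q(\ba)$ is resonant. Let the $i$-th entries of $\ba$ and $\ba'$ differ by $\rho$. As $|\sigma(\ba)-\sigma(\ba')|\le\rho/2$, for some $j\ne i$ the $j$-th entries differ by at least $\rho/(2q)$. Thus the $i$-th and $j$-th sides of $Q(\ba)$ belong to $\mathcal A(Y_i)$ and $\mathcal A(Y_j)$.

The map $\ba\mapsto Q(\ba)$ is injective and preserves weights. For each pair $(i,j)$ apply Lemma~\ref{lem:basic} with $N_l=\|Y_l\|$, and then Lemma~\ref{lem:active}.
\end{proof}

\subsection{The forest of solutions}
Let $\mathcal T$ be the forest of all boxes which contain a solution. These boxes are resonant, and the leaves of $\mathcal T$ are the solutions. A box of $\mathcal T$ is a \emph{head} if it has a sibling in $\mathcal T$, that is, if another box of $\mathcal T$ has the same parent. The \emph{segment} of a head $Q$ consists of $Q$ and of the boxes reached by descending from $Q$ in $\mathcal T$ without meeting another head. It is a chain, and every head strictly below $Q$ lies strictly below the whole segment.

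A solution in a head $Q$ of level $n$ and a solution in one of its siblings differ by at least $r_n$ in some entry, and hence by at least $r_n/q$ in another. Therefore \emph{every head has two active sides}. We fix two such indices $i(Q)\ne j(Q)$. Call the head $Q=v_1\times\dots\times v_q$ \emph{heavy} if
\[
\prod_{l\ne i(Q),j(Q)}\#\widehat v_l>L .
\]

\begin{lemma}\label{lem:heavy}
The heavy heads have total weight at most $C^qL^{-1/3}K^q\|X\|^q$.
\end{lemma}

\begin{proof}
Classify the heavy heads by $i=i(Q)$, $j=j(Q)$ and the integers $g_l\ge0$, $l\ne i,j$, for which $2^{g_l}\le\#\widehat v_l<2^{g_l+1}$. At any one level, the nodes $v$ with $\#\widehat v\ge2^g$ form a family of squared norm at most $(2A+1)2^{-g}\|X\|^2$. By Lemmas~\ref{lem:basic} and~\ref{lem:active}, each class has total weight at most $C^qK^q\|X\|^q\prod_l2^{-g_l/2}$. Since $\prod_l2^{g_l}>2^{-q}L$, we have $\prod_l2^{-g_l/2}\le2^{q/3}L^{-1/3}\prod_l2^{-g_l/6}$. It remains to sum the geometric series.
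\end{proof}

Heavy heads give no control of the two active sides themselves. For these we use a second device. Let $Y\subset X$ consist of the $L$-th, $2L$-th, $3L$-th, \dots\ points of each weight. Call a node \emph{marked} if its parent is a fork of $Y$. The family $\mathcal M$ of marked nodes satisfies
\begin{equation}\label{eq:M}
\|\mathcal M\|^2\le(2A+1)\|Y\|^2\le(2A+1)L^{-1}\|X\|^2 .
\end{equation}

\begin{lemma}\label{lem:runs}
Let $u$ be a node. The points of $u$ which lie in no marked node strictly below $u$ are covered by two runs of at most $L$ points each.
\end{lemma}

\begin{proof}
Every run of $L$ points meets $Y$, which settles the case $\#(u\cap Y)\le1$. Otherwise the lowest node containing $u\cap Y$ is a fork of $Y$, so all its children are marked. The points in question then lie before the first or after the last point of $u\cap Y$.
\end{proof}

Call a head \emph{marked} if some box in its segment has a marked side.

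\begin{lemma}\label{lem:marked}
The marked heads have total weight at most $C^qL^{-1/2}K^q\|X\|^q$.
\end{lemma}

\begin{proof}
Fix $i$ and consider the heads whose segment contains a box with marked $i$-th side. By \eqref{eq:M} it suffices to bound their total weight by $C^qK^q\|\mathcal M\|\|X\|^{q-1}$. Let $h:=\lceil\log_2(8A)\rceil$. Let $\mathcal G$ consist of those heads for which such a box occurs at least $h$ levels below the head.

For a head under consideration which is not in $\mathcal G$, the $i$-th side is a marked node or one of its first $h-1$ ancestors. These nodes form a family of norm at most $\sqrt h\|\mathcal M\|$. Moreover, some side other than the $i$-th is active. Lemmas~\ref{lem:basic} and~\ref{lem:active} give the required bound for these heads.

We shall split $\mathcal G$ into antichains. In any family of nodes or of boxes, define the \emph{height} of a member to be the largest number of terms in a strictly descending chain within the family which starts at that member. Given a family $\mathcal U$ of nodes and $\lambda\ge1$, form a set $Y_\lambda(\mathcal U)\subset X$ by choosing one point in each member of height $\lambda$. Put $Y_0(\mathcal U):=X$. Then
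\begin{equation}\label{eq:height}
\sum_{\lambda\ge1}\|Y_\lambda(\mathcal U)\|^2\le\|\mathcal U\|^2 .
\end{equation}
A member of height $\lambda+1\geq2$ has a descendant of height $\lambda$. Hence a node contains a point of $Y_\lambda(\mathcal U)$ whenever a chain of $\lambda$ members of $\mathcal U$ lies at or below it.

Let $Q\in\mathcal G$ have level $n$ and height $\lambda$, and take a descending chain $Q=Q_1,\dots,Q_\lambda$ in $\mathcal G$. The segments of these heads are disjoint and lie on one descending path. Let $Q'$ be the box of level $n-h$ in the segment of $Q$. A chain of $\lambda$ marked nodes lies at or below the $i$-th side of $Q'$. Each of $Q_2,\dots,Q_\lambda$ has an active side other than the $i$-th. So there is $j\ne i$ such that a chain of
\[
\mu(\lambda):=\lceil(\lambda-1)/q\rceil
\]
active nodes lies below the $j$-th side of $Q'$. We fix such a $j$ and put $Q$ in a class $\mathcal G_{\lambda,j}$.

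Take a solution in $Q'$. Replace its $i$-th and $j$-th entries by points of $Y_\lambda(\mathcal M)$ and $Y_{\mu(\lambda)}(\mathcal A(X))$ lying in the corresponding sides of $Q'$. The resulting tuple $\bb(Q)\in Q'$ satisfies
\[
|\sigma(\bb(Q))|\le2Ar_{n-h}\le r_n/4 .
\]
If $\widetilde Q\ne Q$ belongs to $\mathcal G_{\lambda,j}$, then $\widetilde Q$ and $Q$ have the same height and are therefore disjoint. Thus $\bb(\widetilde Q)\notin Q$, and if the weight vectors agree this forces $|\bb(Q)-\bb(\widetilde Q)|\ge r_n$. Lemma~\ref{lem:sep} now applies to the tuples $\bb(Q)$, $Q\in\mathcal G_{\lambda,j}$, and gives
\[
W(\mathcal G_{\lambda,j})\le C^qK^q\,\|Y_\lambda(\mathcal M)\|\,\|Y_{\mu(\lambda)}(\mathcal A(X))\|\,\|X\|^{q-2}.
\]
By Cauchy--Schwarz and \eqref{eq:height},
\[
\sum_{\lambda\ge1}\|Y_\lambda(\mathcal M)\|\,\|Y_{\mu(\lambda)}(\mathcal A(X))\|\le\|\mathcal M\|\big(\|X\|^2+q\|\mathcal A(X)\|^2\big)^{1/2}.
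\]
We conclude by using Lemma~\ref{lem:active} and summing over $j$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:classes}}
Delete from $\mathcal T$ the edges which join heavy or marked heads to their parents. The top box of each remaining component is a root, a heavy head or a marked head, and it has the same weight as every solution in the component. The roots have total weight at most $2^q\|X\|^q$. By Lemmas~\ref{lem:heavy} and~\ref{lem:marked}, the top boxes have total weight at most $C^q(1+L^{-1/3}K^q)\|X\|^q$. It therefore suffices to split the solutions in each component into at most $4L^{1/6}$ classes satisfying (a).

Consider a component with at least two solutions, and let $u_1\times\dots\times u_q$ be their lowest common ancestor. It has at least two children in the component, and these are heads which are not heavy. So there are $i\ne j$ with
\[
\prod_{l\ne i,j}\#u_l\le L .
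\]
Below this ancestor, the path to any solution $\ba$ in the component consists of segments of unmarked heads. By Lemma~\ref{lem:runs}, each of $a_i$ and $a_j$ lies in one of two fixed runs of at most $L$ points.

Let $I$ consist of the $q/8$ indices $l\ne i,j$ for which $\#u_l$ is smallest. Then
\[
\prod_{l\in I}\#u_l\le L^{q/(8(q-2))}\le L^{1/6}.
\]
Classify the solutions by the entries $a_l$, $l\in I$, and by the runs containing $a_i$ and $a_j$. This gives at most $4L^{1/6}$ classes. Within a class we have $k_l=0$ for $l\in I$, $1+|k_l|\le\#u_l$ for $l\neq i,j$, and $1+|k_l|\le L$ for $l=i,j$. This proves \eqref{eq:pattern}.\qed

\section{The Zygmund--Bonami inequality of finite additive order}\label{sec:zyg}

We show that a large value of $K$ produces an $\eps$-cube of dimension $d+1$, one generator at a time.

\subsection{The smallest generator}
The first generator is needed only approximately, and it can be found at a cost polynomial in $q$.

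\begin{proposition}\label{prop:first}
Suppose that $K\ge4$. There are $\nu\in\Z$, an integer $x_1\ge R$ and an $Rx_1$-separated set $B_1$ such that
\[
B_1\cup(B_1+x_1)\subset\lfloor2^\nu\Xi_0\rfloor,\qquad\kappa(B_1)\ge cq^{-4}K .
\]
\end{proposition}

\begin{proof}
Choose an admissible $B$ with $\kappa(B)^q\ge K^q/2$. Lemma~\ref{lem:sep} with $\mathcal P=\mathcal S$ shows that $\kappa(B)^q\le2^q+Cq^4K_1^2K^{q-2}$, so $K_1\ge cq^{-2}K$. Let $n$ attain the maximum in \eqref{eq:K1}, and let $\mathcal C$ be the corresponding family of clusters. Let $k\ge0$ be the largest integer with $2^k\le\max(1,2^n/(2q))$. Then $1\le2^{n-k}\le4q$, and $\diam\widehat\Gamma\ge R2^k$ for $\Gamma\in\mathcal C$. The integers
\[
b_\Gamma:=\lfloor2^{-k}\min\widehat\Gamma\rfloor,\qquad b'_\Gamma:=\lfloor2^{-k}\max\widehat\Gamma\rfloor
\]
belong to $\lfloor2^{-k}B\rfloor$, satisfy $b_\Gamma'-b_\Gamma\ge R$, and differ from $2^{n-k}\beta(\Gamma)$ by $O(q)$.

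Split $\mathcal C$ into $O(q^2)$ families on which both of these differences are constant. On each family $x_1:=b'_\Gamma-b_\Gamma=O(q)$ is constant, and $\{b_\Gamma\}$ is an injective affine image of $\{\beta(\Gamma)\}$. By \eqref{eq:union}, one family has $\kappa(\{b_\Gamma\})\ge cq^{-1}K_1$. Finally, split $\{b_\Gamma\}$ into residue classes modulo $Rx_1$ and apply \eqref{eq:union} again.
\end{proof}

\subsection{The inverse theorem}
The remaining generators have to be exact differences. For admissible $B$ define
\[
\kappa'(B):=\max\big\{\kappa(B'):\ x\in\Z,\ x\ge1,\ B'\subset B\cap(B-x),\ B'\text{ is $Rx$-separated}\big\}.
\]

\begin{proposition}\label{prop:inverse}
Let $0<\delta\le1$ and let $B$ be admissible with $\kappa(B)\ge\delta K$. Then
\[
\max(1,\kappa'(B))\ge(c\delta)^{172q}K .
\]
\end{proposition}

Let $X\subset B\times2^\Z$ be a weighted set. For $\bk\in\Z^q$ let $\mathcal S_\bk$ be the set of solutions $\ba$ such that $(a_l^{[k_l]})_l$ exists and is also a solution. The proposition rests on the following estimate.

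\begin{lemma}\label{lem:pattern}
If $\bk\ne0$ satisfies \eqref{eq:pattern}, then $W(\mathcal S_\bk)\le\big(4RL\,\kappa'(B)/K\big)^{1/4}K^q\|X\|^q$.
\end{lemma}

\begin{proof}
Put $\eta:=\min(1,4RL\kappa'(B)/K)$. For $0<|k|<L$ and $x\ne0$ let
\[
D_{k,x}:=\{a\in X:\ a^{[k]}\text{ exists and }\xi(a^{[k]})-\xi(a)=x\}.
\]
We first show that
\begin{equation}\label{eq:D}
\|F_{D_{k,x}}\|_q\le\eta K\|D_{k,x}\| .
\end{equation}
The positions of $D=D_{k,x}$ lie in $B\cap(B-x)$, which is a translate of $B\cap(B-|x|)$. A half-open interval of length $|x|$ contains at most $|k|$ points of $D$ of each weight. Divide $\R$ into consecutive half-open intervals of length $R|x|$, and list the points of $D$ in each interval by nonincreasing weight. Let $D^{t,0}$ and $D^{t,1}$ consist of the $t$-th points of the even and of the odd intervals. These sets have $R|x|$-separated positions, and
\[
\|D^{t,\iota}\|\le2^{-\lfloor(t-1)/(R|k|)\rfloor}\|D\|,\qquad t\geq1,\quad\iota=0,1.
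\]
Summing gives $\|F_D\|_q\le4R|k|\kappa'(B)\|D\|$. Since also $\|F_D\|_q\le K\|D\|$, we obtain \eqref{eq:D}.

On $\T^2$ define
\[
G_0(y,z):=F_X(y),\qquad G_k(y,z):=\sum_xF_{D_{k,x}}(y)e(xz)\quad(0<|k|<L).
\]
Expanding the $q$-th power shows that $\|G_k\|_{L^q(\T^2)}^q$ is the total weight of a subset of $\mathcal S$. Hence $\|G_k\|_{L^q_yL^q_z}\le K\|X\|$. For fixed $k\neq0$ the sets $D_{k,x}$ are disjoint, so Parseval's identity, Minkowski's inequality and \eqref{eq:D} give
\[
\|G_k\|_{L^q_yL^2_z}\le\Big(\sum_x\|F_{D_{k,x}}\|_q^2\Big)^{1/2}\le\eta K\|X\| .
\]

Let $s:=\#\{l:k_l\ne0\}$. If $s=1$ then $\mathcal S_\bk$ is empty, so assume that $2\le s\le7q/8$. Define $\theta\in(0,1]$ by $1/s=\theta/2+(1-\theta)/q$. H\"older's inequality yields $\|G_k\|_{L^q_yL^s_z}\le\eta^\theta K\|X\|$ for $k\ne0$, and
\[
\theta s=\frac{1-s/q}{1/2-1/q}\ge\frac14 .
\]
In the next integral only $s$ factors depend on $z$. Applying H\"older's inequality first in $z$ and then in $y$, we get
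\begin{align*}
W(\mathcal S_\bk)&=\iint_{\T^2}\prod_{l\le q/2}G_{k_l}\prod_{l>q/2}\overline{G_{k_l}}\,dz\,dy\\
&\le\|F_X\|_q^{q-s}\prod_{l:\,k_l\ne0}\|G_{k_l}\|_{L^q_yL^s_z}\le\eta^{1/4}K^q\|X\|^q.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
Apply Proposition~\ref{prop:classes}. A solution is either alone in its class, or it belongs to $\mathcal S_\bk$ for some $\bk\ne0$ satisfying \eqref{eq:pattern}. The number of such $\bk$ is at most
\[
L^6\Big(\sum_{k\in\Z}(1+|k|)^{-2}\Big)^q\le3^qL^6.
\]
Use Lemma~\ref{lem:pattern} and take the supremum over $X$. For some constant $C_0\geq1$ and every $L$ we obtain
\[
\delta^qK^q\le\kappa(B)^q\le C_0^q\Big(L^{1/6}+L^{-1/6}K^q+L^7\big(\kappa'(B)/K\big)^{1/4}K^q\Big).
\]
Choose $E:=\lceil2C_0/\delta\rceil$ and $L:=E^{6q}$. Then
\[
2^qE^{-q}\le(E/K)^q+E^{-q}+E^{42q}\big(\kappa'(B)/K\big)^{1/4}.
\]
If $K\ge E^2$ this gives $\kappa'(B)\ge E^{-172q}K$. If $K<E^2$ then $1\ge E^{-172q}K$. As $E\le3C_0/\delta$, the proposition follows.
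\end{proof}

\subsection{Proof of Theorem~\ref{thm:zyg}}
With a constant $c\in(0,1)$ valid in Propositions~\ref{prop:first} and~\ref{prop:inverse}, put
\[
\delta_1:=cq^{-4},\qquad\delta_{j+1}:=(c\delta_j)^{172q}.
\]
Then $\log(1/\delta_d)\le Cq^{d-1}\log q$. We claim that $K\le4/\delta_d$.

Suppose otherwise, so that $\delta_jK>4$ for all $j\le d$. Proposition~\ref{prop:first} provides $\nu$, $x_1$ and an admissible set $B_1$. Applying Proposition~\ref{prop:inverse} repeatedly, we find positive integers $x_2,\dots,x_d$ and admissible sets $B_2,\dots,B_d$ with
\[
B_j\subset B_{j-1}\cap(B_{j-1}-x_j),\qquad B_j\text{ is $Rx_j$-separated},\qquad\kappa(B_j)\ge\delta_jK .
\]
By \eqref{eq:kappa} a single point has $\kappa\le2$. Hence $B_d$ contains two points $z$ and $z+x_{d+1}$, with $x_{d+1}>0$.

Each $x_{j+1}$ is a difference of two points of $B_j$, so $x_{j+1}\ge Rx_j$. All vertices of the cube with base $z$ and generators $x_1,\dots,x_{d+1}$ lie in $B_1\cup(B_1+x_1)$. They are therefore within $1\le x_1/R$ of $2^\nu\Xi$. We have found an $\eps$-cube of $2^\nu\Xi$ of dimension $d+1$, a contradiction.

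Splitting into residue classes modulo $R$ and using \eqref{eq:kappa} and \eqref{eq:union}, we conclude that $\Lambda_q(\lfloor2^n\Xi_0\rfloor)\le4\sqrt R/\delta_d$ for all $n$ and all finite $\Xi_0\subset\Xi$. This proves the theorem when $q$ is a multiple of $8$. The general case follows because $Z_q$ increases with $q$.\qed

\section{A Calder\'on--Zygmund decomposition}\label{sec:CZ}

We now pass from $Z_q(\Xi)$ to multipliers. For smooth symbols, stronger statements are proved in \cite{BCDFPV}; we include a short argument for what we need. As in \cite{NOT} and \cite{BCPV}, the part of each atom with frequencies near the singular set is moved into the good function. Implicit constants in this section are absolute.

\begin{proposition}\label{prop:CZ}
Let $1<p<2$ and $Z:=Z_{p'}(\Xi)<\infty$. If $m$ is a normalized H\"ormander--Mihlin multiplier for $\Xi$, then $\|\mathrm T_m\|_{L^p\to L^{p,\infty}}\lesssim Z$.
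\end{proposition}

\begin{proof}
Write $\rho(\xi):=\dist(\xi,\Xi)$. We first show that, if $g$ is supported in an interval $J$ with $|J|\in2^\Z$, then
\begin{equation}\label{eq:Z}
\int_\R\frac{|\widehat g(\xi)|^2}{(1+|J|\rho(\xi))^2}\,d\xi\lesssim Z^2|J|\langle|g|\rangle_{p,J}^2 .
\end{equation}
When $|J|=1$, duality gives $\sum_{k\in\lfloor\Xi\rfloor}|\widehat g(k+t)|^2\le Z^2\|g\|_p^2$ for every $t$. Integrating over $t\in[-1,2]$ and rescaling, we find for any dyadic length that
\[
\|\widehat g\|_{L^2(\{\rho\le1/|J|\})}\lesssim Z|J|^{1/2}\langle|g|\rangle_{p,J}.
\]
Apply this on each of $2^k$ equal subintervals of $J$ and add. The result is
\[
\|\widehat g\|_{L^2(\{\rho\le2^k/|J|\})}\lesssim2^{k/2}Z|J|^{1/2}\langle|g|\rangle_{p,J},\qquad k\geq0,
\]
which implies \eqref{eq:Z}.

Let $f$ be bounded with compact support and let $\alpha>0$. Let $J$ range over the maximal dyadic intervals with $\langle|f|\rangle_{p,J}>\alpha$, let $O$ be their union, and put $f_J:=f\ind_J$. Then
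\[
|O|\le\alpha^{-p}\|f\|_p^p,\qquad\langle|f_J|\rangle_{p,J}\le2\alpha,\qquad\|f\ind_{\R\setminus O}\|_2^2\le\alpha^{2-p}\|f\|_p^p .
\]
Choose smooth functions $\psi_J$, equal to $1$ on $\{\rho\le1/|J|\}$ and to $0$ on $\{\rho\ge3/|J|\}$, with $|\psi_J^{(k)}|\lesssim|J|^k$ for $0\le k\le2$. Put $h_J:=\mathrm T_{\psi_J}f_J$ and decompose
\[
f=\Big(f\ind_{\R\setminus O}+\sum_Jh_J\Big)+\sum_J(f_J-h_J).
\]

Let $c_J$ be the center of $J$. Plancherel's theorem and \eqref{eq:Z}, applied to $(x-c_J)^kf_J$ for $0\le k\le2$, give $\|(1+|x-c_J|/|J|)^2h_J\|_2\lesssim Z\alpha|J|^{1/2}$. We sum over $J$ by duality, as in \cite{HM}. If $\mathrm M$ is the Hardy--Littlewood maximal operator and $u\in L^2$, Kolmogorov's inequality gives
\[
\sum_J|\langle h_J,u\rangle|\lesssim Z\alpha\int_O(\mathrm M|u|^2)^{1/2}\lesssim Z\alpha|O|^{1/2}\|u\|_2 .
\]
Thus the sums in the decomposition converge in $L^2$, and its first term has squared $L^2$ norm $O(Z^2\alpha^{2-p}\|f\|_p^p)$.

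For the second term we claim that
\begin{equation}\label{eq:bad}
\|\mathrm T_m(f_J-h_J)\|_{L^1(\R\setminus3J)}\lesssim Z\alpha|J| .
\end{equation}
After a translation and a dyadic dilation we may take $J=[-\frac12,\frac12]$. We have $\mathrm T_m(f_J-h_J)=\mathrm T_\zeta f_J$, where $\zeta:=m(1-\psi_J)$ is $C^1$ on $\R$ and $|\zeta'|\lesssim(1+\rho)^{-1}$. Iterating the identity $x\mathrm T_\zeta g=\mathrm T_\zeta(yg)+\frac i{2\pi}\mathrm T_{\zeta'}g$, in which $y$ is the variable of $g$, we obtain
\[
\mathrm T_\zeta f_J(x)=\frac i{2\pi}\sum_{k\ge0}x^{-k-1}\,\mathrm T_{\zeta'}(y^kf_J)(x)\qquad\text{in }L^2(\R\setminus3J).
\]
By \eqref{eq:Z} we have $\|\mathrm T_{\zeta'}(y^kf_J)\|_2\lesssim2^{-k}Z\alpha$, so \eqref{eq:bad} follows from Cauchy--Schwarz. Chebyshev's inequality now yields $|\{|\mathrm T_mf|>Z\alpha\}|\lesssim\alpha^{-p}\|f\|_p^p$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and its consequences}\label{sec:proofs}

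\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection{The upper bounds}
Let $m$ be a normalized H\"ormander--Mihlin multiplier, $1<p\le3/2$ and $q=p'$. Apply Proposition~\ref{prop:CZ} at the exponent $(2q)'$ and interpolate with the $L^2$ bound. The Marcinkiewicz interpolation theorem gives $\|\mathrm T_m\|_{L^p\to L^p}\lesssim qZ_{2q}(\Xi)$, and Theorem~\ref{thm:zyg} gives \eqref{eq:Lp}. The other exponents follow by interpolation and duality.

The functions $\sum_\omega\pm\ind_\omega$ are normalized H\"ormander--Mihlin multipliers. Khintchine's inequality therefore gives \eqref{eq:Lp} for $\LP_\Xi$. If $m$ is a normalized Marcinkiewicz multiplier, each $m\ind_\omega$ is an integral of indicators of subintervals of $\omega$ against a measure of total variation at most $1$. The $\ell^2$-valued bound for the Hilbert transform then yields, with $q=\max(p,p')$,
\[
|\langle\mathrm T_mf,g\rangle|\le\sum_\omega\sup_{I\subset\omega}|\langle\mathrm P_I\mathrm P_\omega f,\mathrm P_\omega g\rangle|\lesssim q\,\|\LP_\Xi f\|_p\|\LP_\Xi g\|_{p'} .
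\]
This completes the proof of \eqref{eq:Lp}.

We deduce \eqref{eq:end} by extrapolation. Take $\alpha=1$, and put $f_0:=f\ind_{\{|f|\le1\}}$ and $f_k:=f\ind_{\{e^{k-1}<|f|\le e^k\}}$ for $k\ge1$. If $|\mathrm Tf|>1$, then either $|\mathrm Tf_0|>1/2$ or $|\mathrm Tf_k|>1/(4k^2)$ for some $k\geq1$. By the $L^2$ bound, the first event has measure $O(\|f_0\|_1)$. For the others use \eqref{eq:Lp} with $p'=q_k:=2+(k/\log(e+k))^{1/d}$. This gives
\begin{align*}
\big|\{|\mathrm Tf_k|>1/(4k^2)\}\big|&\le16k^4\exp\Big(2Cq_k^{d-1}\log q_k+\frac k{q_k-1}\Big)\|f_k\|_1\\
&\le\Psi_d(e^{k-1})^{C'}\|f_k\|_1 .
\end{align*}
Summing over $k$ proves \eqref{eq:end}.

\subsubsection{Optimality}
The examples are built from finite sets which are large compared with their diameter. We write several elements of a smaller example as digits, and after each digit we insert a check digit which destroys the additive relations among the preceding ones.

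\begin{lemma}\label{lem:ex}
Let $d\ge1$ and $\eps_d:=4^{1-d}/100$. For every $n\ge3$ there are an integer $H$ and a set $U\subset\Z\cap[0,H]$, containing $0$ and having no $\eps_d$-cube of dimension $d+1$, such that
\[
\log\#U=n^{d-1}\log n,\qquad\log H\le C_d\,n^d\log n .
\]
\end{lemma}

\begin{proof}
Given an $\eps$-cube of a set, with $\eps\le1/100$, we let $\xi_S$ be a point of the set within $\eps x_1$ of $z_S$. Then
\begin{equation}\label{eq:edge}
x_j/2\le\xi_{S\cup\{j\}}-\xi_S\le2x_j,\qquad j\notin S .
\end{equation}
For $d=1$ take $U=\{0\}\cup\{2^k:\,0\le k\le n-2\}$. Two distinct points of $U$ at distance at most $2x_1$ both lie in $[0,4x_1]$. In an $\eps_1$-cube of dimension $2$ all four points $\xi_S$ would lie there, contradicting $x_2\ge100x_1$.

Suppose that $U$ and $H$ have been constructed for $d$, and write $\eps=\eps_d$. Let $M:=(\#U)^n$ and $V:=\{k+2Mk^2:\,0\le k<M\}$. A sum of two elements of $V$ determines $k_1+k_2$ and $k_1^2+k_2^2$, and so determines the two elements up to order. For $1\le i\le n$ choose an injection $\phi_i:U^i\to V$ with $\phi_i(0)=0$. Put
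\[
D:=\max(H,3M^3),\qquad b:=\lceil16D/\eps\rceil,\qquad t_i:=b^{2(n-i)+1}.
\]
Let $U'$ consist of the integers
\[
\sum_{i=1}^nt_i\big(u_i+b^{-1}\phi_i(u_1,\dots,u_i)\big),\qquad(u_1,\dots,u_n)\in U^n .
\]
Then $0\in U'\subset[0,b^{2n}]$ and $\#U'=M$, which gives the required sizes for $d+1$.

Fix $i$ and let $\pi$ be the sum of the first $i-1$ terms. It is a multiple of $bt_i$, and the point equals $\pi+t_iu_i$ plus a remainder in $[0,\eps t_i/8]$. Consequently, two points whose digits $u_l$ first disagree at $l=i$ are at a distance between $t_i/2$ and $2Dt_i$.

Suppose that $U'$ has an $\eps/4$-cube of dimension $d+2$. By \eqref{eq:edge}, the index $i_j$ of the first disagreement between $\xi_S$ and $\xi_{S\cup\{j\}}$ satisfies $t_{i_j}/4\le x_j\le4Dt_{i_j}$. These ranges are disjoint for different indices. So $i_j$ does not depend on $S$, and $i:=i_1\ge i_2\ge\dots\ge i_{d+2}$.

If $i_{d+1}=i$, the points $\xi_S$ with $S\subset\{1,\dots,d+1\}$ all have the same $\pi$. The corresponding $z_S$ are within $\eps x_1/4+\eps t_i/8\le\eps x_1$ of $\pi+t_iU$. This gives an $\eps$-cube of $U$ of dimension $d+1$, which is excluded.

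If $i_{d+1}<i$, consider $\xi_\emptyset-\xi_{\{d+1\}}-\xi_{\{d+2\}}+\xi_{\{d+1,d+2\}}$. Its modulus is at most $\eps x_1\le Dt_i$. The same alternating sum of the numbers $\pi$ has modulus at most $5Dt_i<bt_i$, and therefore vanishes. Divide it by $bt_i$ and reduce modulo $b$. The alternating sum of the four values of $\phi_{i-1}$ is then a multiple of $b$ of modulus at most $2D$, so it vanishes too. By the choice of $V$ and $\phi_{i-1}$, the point $\xi_\emptyset$ shares the digits $u_1,\dots,u_{i-1}$ with $\xi_{\{d+1\}}$ or with $\xi_{\{d+2\}}$. This contradicts $i_{d+2}\le i_{d+1}<i$.
\end{proof}

Fix $d$, write $\eps=\eps_d$, and let $U_n\subset[0,H_n]$ be the sets of the lemma. Put
\[
\lambda_3:=1,\qquad\lambda_{n+1}:=\lceil16/\eps\rceil\lambda_nH_n,\qquad\Xi:=\bigcup_{n\ge3}\lambda_nU_n\subset\Z .
\]
We check that $\Xi$ has no $\eps/4$-cube of dimension $d+1$. If the larger of two distinct points of $\Xi$ lies in $\lambda_nU_n$, their distance is between $\lambda_n/2$ and $\lambda_nH_n$. Given such a cube, \eqref{eq:edge} with $j=1$ shows that there is a single $n$ with $\lambda_n/4\le x_1\le2\lambda_nH_n$, and that all $\xi_S$ are at most $\lambda_nH_n$. The sets $\lambda_kU_k$ with $k<n$ lie within $\eps\lambda_n/16\le\eps x_1/4$ of $0\in\lambda_nU_n$. So the cube would be an $\eps$-cube of $\lambda_nU_n$, which is impossible.

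Now fix a large $n$ and write $N=\#U_n$ and $H=H_n$. Both \eqref{eq:Lp} and \eqref{eq:end} are dilation invariant, so we may replace $\Xi$ by $\lambda_n^{-1}\Xi$. Then $\Omega_\Xi$ contains $N-2$ intervals $\omega\subset[0,H]$ of integer length. Let $f(x):=H\varphi(Hx)$, where $\varphi$ is a Schwartz function with $\widehat\varphi=1$ on $[0,1]$. For these intervals $|\mathrm P_\omega f(x)|=|\sin(\pi|\omega|x)|/(\pi|x|)$. The sum of the functions $\sin^2(\pi|\omega|x)$ is at most $N-2$ and has mean $(N-2)/2$ on $[0,1]$. Hence
\[
\big|\{x\in[0,1]:\ \LP_\Xi f(x)>c\sqrt N\}\big|\ge1/3 .
\]
Since $\|f\|_p\lesssim H^{1/p'}$ and $\log H\le C_dn\log N$, the choice $n=\lfloor p'/(4C_d)\rfloor$ gives
\[
\|\LP_\Xi\|_{L^p\to L^p}\gtrsim N^{1/4}\ge\exp\big(c_d(p')^{d-1}\log p'\big)
\]
for all $p$ close to $1$. Similarly, \eqref{eq:end} with $\alpha=c\sqrt N$ implies $\sqrt N\lesssim\Psi_d(H)^C$. As $\log\Psi_d(H)\lesssim_dn^{d-1}\log n=\log N$, this fails for large $n$ if $C$ is small. Finally, the additive order of $\Xi$ is exactly $d$. For $d=1$ this is clear, and for $d\ge2$ the lower bound just proved is incompatible with \eqref{eq:Lp} for $d-1$.\qed

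\subsection{Proof of Theorem~\ref{thm:char} and Corollary~\ref{cor}}

\subsubsection{Proof of Theorem~\ref{thm:char}}
The implication (ii)$\Rightarrow$(i) is trivial.

For (i)$\Rightarrow$(iii) we use the classical product computation; compare \cite[Lemma~4]{Leb}. Suppose that $\Xi$ splits the cube \eqref{eq:cube}. This is an open condition, so we may assume that $x_1,\dots,x_d$ are rationally independent. Take a Schwartz function $\varphi$ with $\|\varphi\|_p=1$ and compactly supported Fourier transform, and put
\[
f_\eta(y):=\eta^{1/p}\varphi(\eta y)\,e(zy)\prod_{j=1}^d\big(1+e(x_jy)\big).
\]
For small $\eta>0$ we have $\|\LP_\Xi f_\eta\|_p=2^{d/2}$. By the Kronecker--Weyl theorem, $\|f_\eta\|_p\to\gamma_p^d$ as $\eta\to0$, where $\gamma_p:=\|1+e(\cdot)\|_{L^p(\T)}$. Since $\gamma_p\ne\sqrt2$ for $p\ne2$, the property $\LP(p)$ bounds $d$.

For (iii)$\Rightarrow$(iv), suppose that $\Xi$ has a $1/10$-cube of dimension $d+1$. Since $\Xi$ is null, we can choose $t\in(x_1/4,3x_1/4)$ so that none of the points $z_S+t$, $S\subset\{2,\dots,d+1\}$, belongs to $\Xi$. These points are $8x_1$-separated, and each has a point of $\Xi$ within distance $x_1$ on either side. So $\Xi$ splits a cube of dimension $d$. Under (iii) this is impossible for large $d$.

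For (iv)$\Rightarrow$(ii), Theorem~\ref{thm:main} gives $\|\LP_\Xi f\|_p\lesssim\|f\|_p$ for all $1<p<\infty$. The reverse inequality follows from $|\langle f,g\rangle|\le\|\LP_\Xi f\|_p\|\LP_\Xi g\|_{p'}$.\qed

\subsubsection{Proof of Corollary~\ref{cor}}
By Theorem~\ref{thm:char}, the conclusion of Theorem~\ref{thm:zyg} holds for some $d$. For (a) we argue as in \cite{Kr}, using \cite[Theorem~B]{BCDFPV}. That theorem says that if $1<s\le2$ and $f$ is bounded with compact support, there is a sparse family $\mathcal J$ of intervals with
\[
\LP_\Xi f\lesssim Z_{s'}(\Xi)\sum_{J\in\mathcal J}\langle|f|\rangle_{s,J}\ind_J\qquad\text{a.e.}
\]
Given $w\in A_r$, choose $s>1$ so close to $1$ that $w\in A_{r/s}$. The sparse operator on the right is then bounded on $L^r(w)$. The reverse inequality follows by duality.

For (b), let $E$ be the part of $\lfloor2^n\Xi\rfloor$ in an interval of length $O(H)$. The sum $\sum_{\xi\in E}e(\xi y)$ has modulus at least $\#E/2$ when $|y|\le c/H$. Therefore $\#E\lesssim Z_q(\Xi)^2H^{2/q}$. For large $H$ take $q=(\log H/\log\log H)^{1/d}$ to get $\#E\le\Psi_d(H)^C$; for bounded $H$ this bound is trivial. It remains to choose $n$ with $2^{-n}\le|I|/H<2^{1-n}$.\qed

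\begin{remark}\label{rem:HK}
Suppose that, for every $h>0$, at most $M$ intervals of $\Omega_\Xi$ have length in $[h,2h)$. A $1/10$-cube of dimension $d$ yields $2^{d-1}$ disjoint intervals with endpoints in $\Xi$ and lengths in $[x_1/2,2x_1]$. Up to a null set they are filled by members of $\Omega_\Xi$ of length at most $2x_1$, and all such members have total length at most $8Mx_1$. Thus $2^{d-1}\le16M$, and Theorem~\ref{thm:char} contains the Littlewood--Paley theorem of \cite{Kr}.
\end{remark}

\begin{remark}
A partition of $\Z$ into intervals is determined by a set of cuts $\Xi\subset\Z+\frac12$. For $1<p<\infty$, a sequence is a multiplier of $L^p(\T)$ if and only if its piecewise constant extension is a multiplier of $L^p(\R)$, with comparable norms; see \cite{dL,Jod}. Applied to arbitrary signs on the intervals, this shows that the periodic property $\LP(p)$ of the partition is equivalent to the property $\LP(p)$ of $\Xi$. Hence Theorem~\ref{thm:char} also characterizes the Littlewood--Paley partitions of $\Z$ into intervals, and there too the property does not depend on $p\neq2$.
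\end{remark}

\begin{thebibliography}{99}

\bibitem{BCDFPV} O. Bakas, V. Ciccone, F. Di Plinio, M. Fraccaroli, I. Parissis and M. Vitturi, \emph{Singular multipliers on multiscale Zygmund sets}, arXiv:2406.17521.

\bibitem{BCPV} O. Bakas, V. Ciccone, I. Parissis and M. Vitturi, \emph{Endpoint estimates for higher order Marcinkiewicz multipliers}, arXiv:2401.06083.

\bibitem{Bon} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier \textbf{20} (1970), 335--402.

\bibitem{Bou} J. Bourgain, \emph{Bounded orthogonal systems and the $\Lambda(p)$-set problem}, Acta Math. \textbf{162} (1989), 227--245.

\bibitem{Gar} M. Z. Garaev, \emph{On lower bounds for the $L_1$-norm of exponential sums}, Math. Notes \textbf{68} (2000), 713--720.

\bibitem{HK1} K. E. Hare and I. Klemes, \emph{Properties of Littlewood--Paley sets}, Math. Proc. Cambridge Philos. Soc. \textbf{105} (1989), 485--494.

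\bibitem{HK2} K. E. Hare and I. Klemes, \emph{On permutations of lacunary intervals}, Trans. Amer. Math. Soc. \textbf{347} (1995), 4105--4127.

\bibitem{HM} S. Hofmann and J. M. Martell, \emph{$L^p$ bounds for Riesz transforms and square roots associated to second order elliptic operators}, Publ. Mat. \textbf{47} (2003), 497--515.

\bibitem{Jod} M. Jodeit, \emph{Restrictions and extensions of Fourier multipliers}, Studia Math. \textbf{34} (1970), 215--226.

\bibitem{Kr} S. Kr\'ol, \emph{Marcinkiewicz-type multiplier theorems and Littlewood--Paley inequalities for partitions with prescribed interval lengths}, arXiv:2612.16886.

\bibitem{Leb} V. Lebedev, \emph{Thickness conditions and Littlewood--Paley sets}, arXiv:1304.4695.

\bibitem{dL} K. de Leeuw, \emph{On $L_p$ multipliers}, Ann. of Math. \textbf{81} (1965), 364--379.

\bibitem{NOT} F. Nazarov, R. Oberlin and C. Thiele, \emph{A Calder\'on--Zygmund decomposition for multiple frequencies and an application to an extension of a lemma of Bourgain}, Math. Res. Lett. \textbf{17} (2010), 529--545.

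\bibitem{RdF} J. L. Rubio de Francia, \emph{A Littlewood--Paley inequality for arbitrary intervals}, Rev. Mat. Iberoamericana \textbf{1} (1985), 1--14.

\bibitem{SS} P. Sj\"ogren and P. Sj\"olin, \emph{Littlewood--Paley decompositions and Fourier multipliers with singularities on certain sets}, Ann. Inst. Fourier \textbf{31} (1981), 157--175.

\bibitem{Sz} E. Szemer\'edi, \emph{On sets of integers containing no four elements in arithmetic progression}, Acta Math. Acad. Sci. Hungar. \textbf{20} (1969), 89--104.

\bibitem{TW} T. Tao and J. Wright, \emph{Endpoint multiplier theorems of Marcinkiewicz type}, Rev. Mat. Iberoamericana \textbf{17} (2001), 521--558.

\end{thebibliography}

\end{document}
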